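\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{On Sequences of Bounded Erd\H{o}s Discrepancy}
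\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study sequences whose sums along all homogeneous arithmetic
progressions are bounded. They may have zeros, may take values in a
Hilbert space, and need not be multiplicative. We prove an inverse
theorem: on every interval $[1,N]$, such a sequence is close in mean
square to a linear combination of boundedly many functions
$\chi(n/r)n^{it}$, with $\chi$ a non-principal Dirichlet character. In
particular, its Fourier transform is concentrated on major arcs of width
$O(1/N)$. As an application, a long sequence of discrepancy one and mean
square $\delta$ correlates with one of these functions whose periodic
factor has period $O(1/\delta)$. This order is optimal.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
The {\bf discrepancy} of a sequence $f(1),f(2),\ldots$ is
\[
\disc(f):=\sup_{d,n\in\NN}|f(d)+f(2d)+\cdots+f(nd)| \,.
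\]
Erd\H{o}s \cite{Erd} asked whether it is infinite for every sequence of
signs. Tao \cite{Tao1} proved that it is, even for sequences of unit
vectors in a Hilbert space.

Once zeros are allowed, a sequence can be large on average and still
have finite discrepancy. Every non-principal Dirichlet character $\chi$
is an example. So are the functions
\[
n\mapsto\chi(n/r)\,n^{it}\qquad(r\in\NN,\ t\in\RR) \,,
\]
read as $0$ when $r\nmid n$, and their linear combinations. This leads
to the inverse problem: are these essentially the only examples?

The question goes back, in informal terms, to the Polymath5 project. In
his account of it, Gowers \cite[Sections 3.1 and 3.3.1]{Gow} observes
that the known difficult examples all seem to be built from characters,
and suggests proving that sequences of very low discrepancy have
multiplicative structure. For sequences which are \emph{assumed} to be
multiplicative the answer is known. Following a suggestion of Kalai, Tao
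\cite[Remark 3.1]{Tao1} noted that a multiplicative example of positive
logarithmic mean square pretends to be some $\chi(n)n^{it}$. This rests
on his two-point correlation theorem \cite{Tao2} (see \cite{OAI} for a
recent version with ordinary averages). Exact classifications within
classes of multiplicative functions were then found by Klurman
\cite{Klu}, by Klurman and Mangerel \cite{KM}, who proved Chudakov's
conjecture, and by Klurman, Mangerel, Pohoata and Ter\"av\"ainen
\cite{KMPT}. Weighted versions of Tao's theorem are due to
Frantzikinakis \cite{Fra}.

These results do not transfer to general sequences. The known passage to
multiplicative functions is the Fourier reduction of Polymath5. It only
looks at highly divisible integers, which have density zero, and it
yields nothing for a sequence vanishing there \cite[Remark 2.1]{Tao1}.

Our aim is to solve the inverse problem with no multiplicativity
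assumption. The main result is Theorem \ref{thm:main}. For each $\eps>0$
it provides one finite list of functions $\chi(n/r)n^{it}$ whose span
comes within $\eps$, in mean square on $[1,N]$, of every sequence of
discrepancy at most one. It holds for every $N$, with ordinary averages,
and for values in any Hilbert space.

The proof shows that $f$ is nearly periodic first on intervals of bounded
length, then on intervals of length $N^\delta$, and finally on intervals
of length comparable to $N$. The first step is short. The other two cross
an unbounded number of scales, and the main work is to make the losses
summable. Several ideas come from earlier work. Detecting Fourier mass by
mean squares of sums along progressions is due to Roth \cite{Roth}.
Comparing such quadratic forms with diagonal ones was proposed in
Polymath5, see \cite{Gow}. The first step uses Tao's entropy decrement
argument \cite{Tao2}, in the ergodic and conditional forms of
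\cite{FH,TT}. The second uses a trace method for the prime divisibility
graph, as do Helfgott and Radziwi{\l}{\l} \cite{HR}. An extra average over
shifts makes our count much simpler and allows primes as large as a power
of $N$. The division into many ranges with summable errors is also a
feature of the work of Matom\"aki and Radziwi{\l}{\l} \cite{MR}. The only
number theoretic results that we use without proof are classical.

Here is the plan of the article. Section \ref{sec:prel} fixes notation
and states those classical results. The three steps are carried out in
Sections \ref{sec:local}, \ref{sec:power} and \ref{sec:mellin}. We
combine them in Section \ref{sec:main}. Section \ref{sec:appl} contains
the applications to major arcs, to correlation with a single character,
and to partial colourings.

\section{General background and notation}\label{sec:prel}
Throughout, $\cH$ is a complex Hilbert space with norm $|\cdot|$. Our
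proofs concern finitely supported sequences, so we take $\cH$ to be
finite dimensional. No constant depends on $\cH$, and a supremum over
sequences includes the supremum over $\cH$. We write $\|\cdot\|$ for the
norm of $\ell^2(\ZZ,\cH)$ and $\langle\cdot,\cdot\rangle$ for both inner
products. Implied constants are absolute unless subscripts say otherwise.

We put $\TT=\RR/\ZZ$ and $e(\alpha)=e^{2\pi i\alpha}$, and $|\alpha|_\TT$
is the distance from $\alpha$ to $\ZZ$. The letters $p,p'$ denote primes,
and
\[
\xi_p(m):=1_{p\mid m}-1/p \,.
\]
An integer is {\bf $Y$-rough} if it has no prime factor $\le Y$. The
Fej\'er kernel is
\[
F_J(\alpha):=\sum_{|j|<J}\Big(1-\frac{|j|}J\Big)e(j\alpha)
=\frac{\sin^2\pi J\alpha}{J\sin^2\pi\alpha} \,.
\]

\begin{definition}
A {\bf twisted character} is a function $\beta(n)=\chi(n/r)n^{it}$ on
$\NN$, where $\chi$ is a non-principal character modulo some $q$,
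$r\in\NN$ and $t\in\RR$. We call $qr$ its {\bf level}.
\end{definition}

The following fact is standard.

\begin{lemma}\label{lem:examples}
Twisted characters have finite discrepancy.
\end{lemma}
\begin{proof}
Put $d'=d/(d,r)$ and $r'=r/(d,r)$. Then $\beta(kd)=0$ unless $k=r'l$, and
$\beta(r'ld)=\chi(d')(r'd)^{it}\chi(l)l^{it}$. So we must bound the
partial sums of $\chi(l)l^{it}$. Being periodic of mean zero, $\chi$ is
the second difference of a periodic sequence. Sum by parts twice, and use
that the second differences of $l^{it}$ are $O_t(l^{-2})$.
\end{proof}

\begin{definition}
We denote by $\cD_N$ the set of all $f:\ZZ\to\cH$ supported in $[1,N]$
with $\disc(f)\le1$. For $f\in\cD_N$ we put
$\widehat f(\alpha)=\sum_nf(n)e(-n\alpha)$ and call
$\sigma_f:=N^{-1}|\widehat f(\alpha)|^2d\alpha$ the {\bf spectral
measure} of $f$.
\end{definition}

Truncating a sequence to $[1,N]$ does not increase its discrepancy, so
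infinite sequences are covered too. Every $f\in\cD_N$ satisfies
$|f|\le1$, hence $\sigma_f(\TT)\le1$.

We use the discrepancy mainly through one family of operators. Let
$J\in\NN$, let $\cP\subset\NN$ be finite, and put $L=\sum_{d\in\cP}1/d$.
Define
\[
S_df(n):=\sum_{j=0}^{J-1}f(d(n+j)) \,,\qquad
T:=\frac1{LJ}\sum_{d\in\cP}S_d^*S_d \,.
\]
Then $T$ is positive semidefinite, and
\begin{equation}\label{eq:T}
Tf(m)=\frac1L\sum_{d\in\cP,\ d\mid m}\ \sum_{|j|<J}
\Big(1-\frac{|j|}J\Big)f(m+jd) \,.
\end{equation}
The letters $L$ and $T$ always refer to the current choice of $\cP$ and
$J$.

\begin{lemma}\label{lem:T}
If $f\in\cD_N$ and $J\max\cP\le N$, then $\langle Tf,f\rangle\le8N/J$.
\end{lemma}
\begin{proof}
We have $|S_df(n)|\le2$, and $S_df(n)\ne0$ for at most $N/d+J\le2N/d$
values of $n$.
\end{proof}

Besides the theorems of Mertens and Dirichlet on primes, we need three
results.

\begin{theorem}[Vinogradov, see {\cite[Ch.~25]{Dav}}]\label{thm:vin}
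If $|\theta-a/q|\le q^{-2}$ with $(a,q)=1$, then for $X\ge2$
\[
\sum_{p\le X}(\log p)\,e(p\theta)\ll
\big(Xq^{-1/2}+X^{4/5}+(Xq)^{1/2}\big)(\log X)^4 \,.
\]
For irrational $\theta$ the sequence $(p\theta)$ is equidistributed in
$\TT$.
\end{theorem}

\begin{theorem}[van der Corput, see {\cite[Thms.~5.9, 5.11, 5.13]{Tit}}]
\label{thm:vdc}
Let $l\ge2$ and $\kappa=1/(2^l-2)$. Let $\phi$ be a real $C^l$ function
on an interval $I$ of length $M\ge1$, with
$0<\lambda\le|\phi^{(l)}|\le C\lambda$. Then
\[
\sum_{n\in I}e(\phi(n))\ll_{l,C}M\lambda^{\kappa}
+M^{1-2^{2-l}}\lambda^{-\kappa} \,.
\]
\end{theorem}

\begin{theorem}[Lower bound sieve, see {\cite[Fundamental Lemma 6.3]{IK}}]
\label{thm:sieve}
There is an absolute constant $s_0\ge1$ with the following property. If
$Y\ge\max(Q,2)$ and $(b,Q)=1$, then every interval of length
$\ell\ge Y^{s_0}$ contains $\gg\ell/(\varphi(Q)\log Y)$ integers which
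are $Y$-rough and congruent to $b$ modulo $Q$.
\end{theorem}

\section{Limits of spectral measures}\label{sec:local}
In this section we show that every limit of the measures $\sigma_f$ is
pure point, with rational atoms. In other words, the limiting
autocorrelation is almost periodic. We first remove the condition
$d\mid m$ from \eqref{eq:T} when $d$ runs over small primes.

\begin{lemma}\label{lem:entropy}
Let $j\ge0$ and $0<\eta<1$. There is $C=C(j,\eta)$ such that, for every
finite set $\cP$ of primes,
\[
\limsup_{N\to\infty}\ \sup_f\ \sum_{p\in\cP}\Big|\frac1N\sum_{m=1}^N
\xi_p(m)\langle f(m+jp),f(m)\rangle\Big|\le6\eta L+C\sqrt L \,.
\]
The supremum is over all $f:\ZZ\to\cH$ with $|f|\le1$.
\end{lemma}
\begin{proof}
We first prove the bound $O_{j,\cA}(\sqrt L)$ for the supremum over
sequences with values in a fixed finite set $\cA\subset\CC$. Take
sequences $z_N$ realising the upper limit, and let $m$ be uniform in
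$[1,N]$. Along a subsequence, $\big((z_N(m+i))_i,(m\bmod p)_p\big)$
converges in law to some $\big((Z_i)_i,(y_p)_p\big)$. The $y_p$ are
independent and uniform, and the law is invariant under
$(Z_i,y_p)\mapsto(Z_{i+1},y_p+1)$. So the term belonging to $p$ tends to
$|e_p|/p$, where
\[
e_p=\EE\sum_{i=1}^p\xi_p(y_p+i)Z_{i+jp}\overline{Z_i} \,.
\]

For $k\ge0$ put $n_k=(j+1)2^{k+1}$, $X_k=(Z_1,\ldots,Z_{n_k})$ and
$\mathbf y_k=(y_p)_{p\le2^k}$. Write $\Ent$ for Shannon entropy and
$\mathrm I$ for mutual information. Let
$h_k=\Ent(X_k\mid\mathbf y_k)/n_k$, so $0\le h_k\le\log|\cA|$.
Subadditivity and invariance give the first inequality below, and
independence of the $y_p$ gives the second:
\[
h_{k+1}\le\frac{\Ent(X_k\mid\mathbf y_{k+1})}{n_k}
\le h_k-\frac1{n_k}\sum_{2^k<p\le2^{k+1}}\mathrm I(X_k;y_p) \,.
\]
For $2^k<p\le2^{k+1}$, the sum
$\sum_{i=1}^p1_{p\mid y_p+i}Z_{i+jp}\overline{Z_i}$ is a function of
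$(X_k,y_p)$. It has a single term, so it is $O_\cA(1)$. Its mean changes
by $e_p$ when $y_p$ is replaced by a copy independent of $X_k$. Pinsker's
inequality therefore gives $|e_p|^2\ll_\cA\mathrm I(X_k;y_p)$. Summing
over $k$ we get $\sum_p|e_p|^2/p\ll_{j,\cA}1$, and the Cauchy--Schwarz
inequality gives the claimed bound.

For general $f$, let $\omega$ be a standard complex Gaussian vector in
$\cH$ and put $\zeta(m)=\langle f(m),\omega\rangle$. Then
$\EE\,\zeta(m')\overline{\zeta(m)}=\langle f(m'),f(m)\rangle$. Round
$\zeta(m)$ to a fine grid inside a large disc, and to $0$ outside it.
This gives $z(m)$ in a finite set $\cA$ depending only on $\eta$, with
$\EE|z(m)-\zeta(m)|^2\le\eta^2$. Hence
\[
\big|\EE\,z(m')\overline{z(m)}-\langle f(m'),f(m)\rangle\big|\le3\eta \,.
\]
Since $N^{-1}\sum_{m\le N}|\xi_p(m)|\le2/p$, the lemma follows from the
first part, which is uniform in $z$.
\end{proof}

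\begin{proposition}\label{prop:local}
Let $\sigma$ be a weak limit of measures $\sigma_{f_N}$, where
$f_N\in\cD_N$ and $N\to\infty$ along some sequence. Let $w_q$ be the mass
that $\sigma$ gives to the reduced fractions with denominator $q$. Then
$\sigma$ is carried by $\QQ/\ZZ$, and
\[
\sum_{q\ge1}q\,w_q\le160 \,.
\]
\end{proposition}
\begin{proof}
Fix $J$ and let $\cP$ be the set of primes up to $X$. Expand
$\langle Tf_N,f_N\rangle$ by \eqref{eq:T}. The terms for $j$ and $-j$ are
complex conjugates. Lemmas \ref{lem:T} and \ref{lem:entropy} give
\[
\int_\TT\frac1L\sum_{p\le X}\frac{F_J(p\alpha)}p\,d\sigma(\alpha)
\le\frac8J+12J\eta+O_{J,\eta}(L^{-1/2}) \,.
\]
The integrand is at most $J$. As $X\to\infty$ it tends to $1$ for
irrational $\alpha$, by Theorem \ref{thm:vin}. At a reduced fraction
$a/q$ it tends to $\varphi(q)^{-1}\sum_{(b,q)=1}F_J(b/q)\ge F_J(1/q)/q$.
Letting $X\to\infty$ and then $\eta\to0$, we obtain
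\[
J\sigma\big(\TT\setminus(\QQ/\ZZ)\big)+J^2w_1
+\sum_{q\ge2}\frac{w_q}q\,\frac{\sin^2(\pi J/q)}{\sin^2(\pi/q)}\le8 \,.
\]
As $J$ is arbitrary, the first two terms vanish. For $q\ge2$ the mean of
$\sin^2(\pi J/q)$ over $J$ is $1/2$. Fatou's lemma now gives
$\sum_qqw_q\le16\pi^2<160$.
\end{proof}

For $Q,H\in\NN$ we measure the failure of $f\in\cD_N$ to be $Q$-periodic
on intervals of length $QH$ as follows. Put
$M_Hf(m):=H^{-1}\sum_{s=0}^{H-1}f(m+Qs)$ and
\[
\Delta_f(H):=\frac{\|f\|^2-\|M_Hf\|^2}N
=\int_\TT\Big(1-\frac{F_H(Q\alpha)}H\Big)d\sigma_f(\alpha) \,.
\]
The integrand is continuous, lies in $[0,1]$, and vanishes where
$Q\alpha=0$. So weak compactness and Proposition \ref{prop:local} give
the next statement.

\begin{corollary}\label{cor:local}
Let $Q=q_0!$. For each fixed $H$,
\[
\limsup_{N\to\infty}\ \sup_{f\in\cD_N}\Delta_f(H)\le160/q_0 \,.
\]
\end{corollary}

\section{Near periodicity on intervals of power length}\label{sec:power}
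The goal of this section is to let $H$ in Corollary \ref{cor:local} grow
to a power of $N$. The modulus $Q$ stays fixed, and $H_0(Q)$ denotes a
sufficiently large constant.

\subsection{Sampling along large primes}
Lemma \ref{lem:entropy} concerns a fixed set of primes. For a sequence
which varies slowly in each class modulo $Q$, we can handle much larger
ones.

\begin{lemma}\label{lem:trace}
Let $H\ge H_0(Q)$ and $2\le A\le\log H$ be integers, and let
$N\ge H^{100A^2}$. Let $\cP$ be a set of primes in $(H,H^A]$ with
$L\ge1$. Suppose that $g:\ZZ\to\cH$ is supported in $[-N,2N]$, and that
$|g(m)|\le2$ and $|g(m+Q)-g(m)|\le4/H$ for all $m$. Then, for every
integer $j$ with $|j|\le A$,
\[
\sum_m\Big|\sum_{p\in\cP}\xi_p(m)g(m+jp)\Big|^2\ll LN \,.
\]
\end{lemma}
\begin{proof}
Note that $L\ll\log H$. Expand the square. The terms with equal primes
contribute $O(LN)$. We show that the remaining part
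\[
\Sigma=\sum_{p\ne p'}\sum_m(\xi_p\xi_{p'})(m)\,
\langle g(m+jp),g(m+jp')\rangle
\]
is $O(N)$.

\emph{Step 1: Reduction to a trace.} Put $h=\lfloor\sqrt H\rfloor$.
Replace $m$ by $m+Qs$ and average over $1\le s\le h$. Deleting the shift
$Qs$ inside $g$ changes each inner product by $O(h/H)$. The mean of
$|\xi_p\xi_{p'}|$ is at most $4/(pp')$, so the total change is
$O(L^2Nh/H)=O(N)$. With $x=m+jp'$ we get
$\Sigma=\langle Wg,g\rangle+O(N)$, where
\[
Wg(x)=\sum_{p\ne p'}\frac1h\sum_{s=1}^h
(\xi_p\xi_{p'})(x-jp'+Qs)\,g(x+jp-jp') \,.
\]
The matrix $W$ is real, and exchanging $p$ and $p'$ shows that it is
symmetric. Its entries vanish at distance more than $R=H^{2A}$ from the
diagonal. Let $W_y$ be its compression to $[y,y+3R)$. Then
$R\langle Wg,g\rangle=\sum_y\langle W_yg,g1_{[y+R,y+2R)}\rangle$. Write
$\EE_y$ for the average over $|y|\le3N$, and put $k=10A$. It follows that
\begin{equation}\label{eq:trace}
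|\langle Wg,g\rangle|\ll N\,\EE_y\|W_y\|_{\mathrm{op}}
\le N\big(\EE_y\tr W_y^{2k}\big)^{1/2k} \,.
\end{equation}

\emph{Step 2: Expansion.} The trace is a sum over $0\le x_0<3R$ and over
tuples $(p_i,p_i')_{i\le2k}$ with $p_i\ne p_i'$. The tuples are
restricted by requiring the path $x_i=x_{i-1}+jp_i-jp_i'$ to be closed
and to stay in $[0,3R)$. This restriction does not involve $y$. The
summand is the average over $s_1,\ldots,s_{2k}\in[1,h]$ of
\[
\prod_{i=1}^{2k}(\xi_{p_i}\xi_{p_i'})(y+z_i) \,,\qquad
z_i=x_{i-1}-jp_i'+Qs_i \,.
\]
Both the number of tuples and the period of this product in $y$ are at
most $H^{4kA}$. So we may replace $\EE_y$ by the mean over a full period,
at a total cost $O(RH^{8kA}/N)=O(Rh^{-k})$.

That mean factors over the distinct primes of the tuple. It vanishes if
some prime occurs only once, and we discard such tuples. Suppose that $p$
occurs $r_p\ge2$ times, and that the corresponding $z_i$ occupy $c_p$
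classes modulo $p$. The factor belonging to $p$ has modulus at most
\[
\frac{c_p}p\,p^{-(c_p-1)}+p^{-r_p}\le\frac{2^{r_p}}p\,h^{-(c_p-1)} \,.
\]

\emph{Step 3: The average over the shifts.} Fix a remaining tuple. It has
at most $2k$ distinct primes. Call an index $i$ \emph{old} if $p_i$ or
$p_i'$ occurs at a smaller index, and then choose such a prime $\pi_i$.
Every other index introduces two new primes, so at least $k$ indices are
old.

For old $i$, put $\theta_i=1$ if $z_i\equiv z_{i'}\pmod{\pi_i}$ for some
$i'<i$, and $\theta_i=1/h$ otherwise. In the second case $z_i$ occupies
an additional class modulo $\pi_i$. Hence
$\prod_ph^{-(c_p-1)}\le\prod_{i\text{ old}}\theta_i$. Now $\theta_i$
depends only on $s_1,\ldots,s_i$, and $\pi_i>\max(h,Q)$. Given
$s_1,\ldots,s_{i-1}$, at most $2k-1$ values of $s_i$ therefore make
$\theta_i=1$. So the average of $\theta_i$ over $s_i$ is at most
$2k/h\le1$, and the average of $\prod\theta_i$ is at most $(2k/h)^k$.

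There are at most $(4k)^{4k}$ patterns of coincidences among the $4k$
primes. For each relevant pattern, the sum of $\prod_p1/p$ is at most
$L^{2k}$. Thus
\[
\EE_y\tr W_y^{2k}\ll R\,(8k)^{4k}L^{2k}(2k/h)^k \,.
\]
As $R^{1/2k}=H^{1/10}$, the right side of \eqref{eq:trace} is
$\ll NH^{1/10}k^{5/2}Lh^{-1/2}\ll N$.
\end{proof}

\subsection{Passing from one scale to the next}
We now compare $\Delta_f$ at two scales. The error decreases as the
scales move apart, and this will make the errors summable.

\begin{proposition}\label{prop:band}
There is an absolute constant $B_0$ with the following property. Let
$H\ge H_0(Q)$ and $B_0\le B\le\sqrt{\log H}$ be integers, and let
$N\ge H^{100B^4}$. Then every $f\in\cD_N$ satisfies
\[
|\Delta_f(H^B)-\Delta_f(H)|\ll(\log B)^{-1/6} \,.
\]
\end{proposition}
\begin{proof}
Put $H'=H^B$, $A=B^2$ and $g=(M_H^*M_H-M_{H'}^*M_{H'})f$. Then
$\langle f,g\rangle=N(\Delta_f(H')-\Delta_f(H))$, and $g$ satisfies the
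hypotheses of Lemma \ref{lem:trace}. Let $\cP$ be the set of primes in
$(H'^{10},H^A]$, so that $L\asymp\log B$. Let $J=\lceil L^{1/3}\rceil$.

We claim that for $0<|j|<J$
\begin{equation}\label{eq:minor}
\Big\|\sum_{p\in\cP}\frac1p\,g(\cdot+jp)\Big\|\ll\sqrt N \,.
\end{equation}
By Parseval's identity it is enough to show that
\[
\Big(\frac{F_H(Q\alpha)}H-\frac{F_{H'}(Q\alpha)}{H'}\Big)
\sum_{p\in\cP}\frac{e(jp\alpha)}p\ll1
\]
for all $\alpha$. The first factor has modulus at most $1$. It is
$O(1/H)$ unless $H'^{-2}<|Q\alpha|_\TT<H^{-1/2}$, so assume these
inequalities. Choose a reduced fraction with $q\le H'^4$ and
$|j\alpha-a/q|\le1/(qH'^4)$. Then $|qjQ\alpha|_\TT\le QH'^{-4}<H'^{-2}$.
If we had $q|j|\le\sqrt H/2$, then
$|qjQ\alpha|_\TT=q|j|\,|Q\alpha|_\TT>H'^{-2}$, a contradiction. Hence
$q\ge H^{1/3}$. Theorem \ref{thm:vin} gives
\[
\sum_{p\le X}(\log p)e(jp\alpha)\ll XH^{-1/6}(\log H)^8
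\qquad(H'^{10}\le X\le H^A) \,.
\]
By partial summation the second factor is $O(1)$, which proves
\eqref{eq:minor}.

Insert $1_{p\mid m}=\xi_p(m)+1/p$ in \eqref{eq:T}. For $j=0$ the terms
$1/p$ reproduce $g$. Lemma \ref{lem:trace} and \eqref{eq:minor} bound all
other terms, so
\[
\|Tg-g\|\ll J\sqrt{N/L}\ll L^{-1/6}\sqrt N \,.
\]
In particular $\langle Tg,g\rangle\ll N$. Positivity of $T$ and Lemma
\ref{lem:T} now yield
\[
|\langle f,g\rangle|\le
\langle Tf,f\rangle^{1/2}\langle Tg,g\rangle^{1/2}+\|f\|\,\|Tg-g\|
\ll L^{-1/6}N \,. \qedhere
\]
\end{proof}

\begin{theorem}\label{thm:power}
For every $\eps>0$ there are $Q\in\NN$ and $\delta>0$ with the following
property. For each large $N$ there is an integer $H$ with
$N^\delta\le H\le N^{1/2}$ such that $\Delta_f(H)\le\eps$ for all
$f\in\cD_N$.
\end{theorem}
\begin{proof}
Take $Q=q_0!$ with $160/q_0<\eps/2$. Let $w$ be large in terms of $Q$ and
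$\eps$, and put $H_1=\lceil\exp\exp w\rceil$. For large $N$, Corollary
\ref{cor:local} gives $\Delta_f(H_1)\le\eps/2$.

Write $U=\log\log N$. Given $H_i$, put $u_i=\log\log H_i$ and
$a_i=\min(u_i,U-u_i)$. Stop if $U-u_i<w$. Otherwise $a_i\ge w$, and we
set
\[
B_i=\lfloor e^{a_i/6}\rfloor \,,\qquad H_{i+1}=H_i^{B_i} \,.
\]
Then $B_0\le B_i\le\sqrt{\log H_i}$ and
$100B_i^4\log H_i\le e^{a_i+u_i}\le\log N$. So Proposition
\ref{prop:band} gives $|\Delta_f(H_{i+1})-\Delta_f(H_i)|\ll a_i^{-1/6}$.

We have $a_i/7\le u_{i+1}-u_i\le a_i/6$. Hence the process stops, and for
each $l\ge0$ only $O(1)$ indices satisfy $2^lw\le a_i<2^{l+1}w$. The
total change of $\Delta_f$ is thus $O(w^{-1/6})$, which is at most
$\eps/2$. At the final index we have $5w/6\le U-u_i<w$. So the final
$H_i$ lies between $N^\delta$ and $N^{1/2}$, where $\delta=e^{-w}$.
\end{proof}

\section{Concentration of the Mellin transform}\label{sec:mellin}
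When $H$ approaches $N$, too few primes remain between $H$ and $N$ for
the preceding argument. In this section we treat the remaining scales by
decomposing $f$ into the functions $n^{it}$ and showing that large values
of $t$ carry little mass. For $c:\ZZ/Q\ZZ\to\cH$ we write
$\|c\|_Q^2=Q^{-1}\sum_y|c(y)|^2$.

\subsection{A single frequency}
For large $Z$ we take
\[
\cP=\big\{pp':\ \log Z<p\le\exp\sqrt{\log Z}<p'\le Z^{1/100}\big\} \,,
\qquad J=\lfloor L\rfloor \,.
\]
By Mertens' theorem,
\begin{equation}\label{eq:P}
J\asymp L\asymp(\log\log Z)^2 \,,\qquad
\sum_{d,d'\in\cP}\frac1{[d,d']}\ll L^2 \,.
\end{equation}
We use two primes because the exponent $2$ in \eqref{eq:P} is needed for
summability. The next lemma says that a sequence cannot both resemble
$c(k)k^{-1/2+it}$ and have small sums along homogeneous progressions.

\begin{lemma}\label{lem:freq}
Let $Q,B\in\NN$, let $Z\ge Z_0(Q,B)$ and let $Z^2\le|t|\le Z^B$. For all
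$c:\ZZ/Q\ZZ\to\cH$ and $\psi:[1,Z]\cap\ZZ\to\cH$ we have
$\|c\|_Q^2\log Z\ll E_1+E_2$, where
\[
E_1=\sum_{k\le Z}|\psi(k)-c(k)k^{-1/2+it}|^2 \,,\qquad
E_2=\frac1{LJ}\sum_{d\in\cP}\sum_{\substack{n\ge1\\ d(n+J)\le Z}}
|S_d\psi(n)|^2 \,.
\]
The implied constant is absolute.
\end{lemma}
\begin{proof}
Put $v(k)=c(k)k^{-1/2+it}$ for $\sqrt Z\le k\le Z/2$, and $v(k)=0$
otherwise. Let $r\ge1$ be coprime to $Q$, and let
$r,|h|,|h'|\le Z^{1/25}$. We claim that
\begin{equation}\label{eq:corr}
\sum_{r\mid k}\langle v(k+h),v(k+h')\rangle
=\frac{\|c\|_Q^2}r\Big(\frac{1_{h=h'}}2\log Z+O_{Q,B}(1)\Big) \,.
\end{equation}
Split the sum into $Q$ progressions $k=rQx+k_0$. The factors involving
$c$ are constant on each of them, and $k_0$ runs through all classes
modulo $Q$. For $h=h'$ the claim follows by summing $1/(k+h)$.

For $h\ne h'$ consider a range $X\le k\le2X$ with $\sqrt Z/2\le X\le Z$.
Then $x$ runs over an interval of length at most $M=X/(rQ)$, and
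$Z^{2/5}\le M\le Z$. The phase
$\phi(x)=\frac t{2\pi}\log\frac{k+h}{k+h'}$ satisfies
\[
|\phi^{(l)}(x)|\asymp_l\lambda_l:=\frac{|t|\,|h-h'|}X\,M^{-l} \,.
\]
As $M\le\lambda_0\le M^{3B}$, there is $l$ with $2\le l\le3B+2$ and
$M^{-3/2}<\lambda_l\le M^{-1/2}$. By Theorem \ref{thm:vdc}, the sum of
$e(\phi(x))$ over any subinterval is $O_B(M^{1-\eta})$ for some
$\eta=\eta(B)>0$. Partial summation against the weight
$((k+h)(k+h'))^{-1/2}$ gives $O_B(M^{-\eta}/r)$. Summing over dyadic $X$
and over the progressions proves \eqref{eq:corr}.

Put $a^2=\|c\|_Q^2\log Z$. From \eqref{eq:T} and \eqref{eq:corr} we get
\[
\langle Tv,v\rangle=\|c\|_Q^2\big(\tfrac12\log Z+O_{Q,B}(J)\big)
\asymp a^2 \,.
\]
All prime factors of the elements of $\cP$ exceed $J$. So an equality
$jd=j'd'$ with $|j|,|j'|<J$ forces $j=j'=0$ or $(j,d)=(j',d')$. Using
\eqref{eq:corr} with $r=[d,d']$, and then \eqref{eq:P}, we find
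\[
\|Tv\|^2\le\frac{\|c\|_Q^2}{L^2}\Big(
\sum_{d,d'\in\cP}\frac{\log Z+O_{Q,B}(J^2)}{[d,d']}+JL\log Z\Big)
\ll a^2 \,.
\]

Let $\psi_0=\psi1_{[\sqrt Z/2,Z]}$. Then
$\|v-\psi_0\|\le\sqrt{E_1}+O_Q(\|c\|_Q)$. If $S_dv(n)\ne0$, the interval
$[dn,d(n+J)]$ lies in $[\sqrt Z/2,Z]$. Therefore
$|\langle Tv,\psi_0\rangle|\le\langle Tv,v\rangle^{1/2}\sqrt{E_2}$, by
the Cauchy--Schwarz inequality. Altogether,
\[
a^2\ll|\langle Tv,v-\psi_0\rangle|+|\langle Tv,\psi_0\rangle|
\ll a\big(\sqrt{E_1}+\sqrt{E_2}+O_Q(a/\sqrt{\log Z})\big) \,.
\]
For large $Z$ the last term is absorbed by the left side.
\end{proof}

\subsection{All large frequencies}
Fix $\eps,\delta\in(0,1)$ and $Q$, and let $N$ be large. Suppose that
\begin{equation}\label{eq:setting}
f\in\cD_N \,,\qquad N^\delta\le H\le N^{1/2} \,,\qquad
\Delta_f(H)\le\eps \,.
\end{equation}
Put $g=M_H^*M_Hf$. Since $0\le F_H/H\le1$, we have
$\|f-g\|^2\le N\Delta_f(H)\le\eps N$. For $x>0$ and $y\in\ZZ/Q\ZZ$ define
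$G(x,y)=g(m)$, where $m\equiv y\pmod Q$ and $x\le m<x+Q$. Then $|G|\le1$,
$G(x,y)=0$ for $x>2N$, and
\begin{equation}\label{eq:lip}
|G(x,y)-G(x',y)|\le2(|x-x'|+1)/H \,.
\end{equation}

The Mellin transform
$\cM u(t)=(2\pi)^{-1/2}\int_0^\infty u(x)x^{-1/2-it}dx$ is unitary from
$L^2(0,\infty)$ to $L^2(\RR)$. It maps $u(k\,\cdot)$ to
$k^{-1/2+it}\cM u(t)$. We set
\[
c_t(y):=\cM[G(\cdot,y)](t) \,,\qquad
\nu(E):=\frac1N\int_E\|c_t\|_Q^2\,dt \,.
\]

\begin{proposition}\label{prop:mellin}
There is $K=K(\eps,\delta,Q)$ such that, for all large $N$,
\eqref{eq:setting} implies $\nu(\{|t|>K\})\ll\eps$. The implied constant
is absolute.
\end{proposition}
\begin{proof}
\emph{Step 1: The range $|t|>N$.} Let $0\le\tau\le2/N$. By
\eqref{eq:lip}, the function $e^{\tau/2}G(e^\tau x,y)-G(x,y)$ is
$O(1/H)$, and it vanishes for $x>2N$. Hence
$\int|e^{i\tau t}-1|^2d\nu(t)\ll H^{-2}$. For $|t|>N$ the average of the
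integrand over $\tau$ is at least $1$. So $\nu(\{|t|>N\})\ll H^{-2}$.

\emph{Step 2: Sampling along rough differences.} Define $Y$ by
$Y^{s_0+1}=N^{\delta/2}$, and put $\ell=Y^{s_0}$. Choose a reduced class
$b$ modulo $Q$ uniformly at random. Then, for each $i\ge0$, choose
uniformly a $Y$-rough integer $D_i\equiv b\pmod Q$ in
$I_i=(i\ell,(i+1)\ell]$. By Theorem \ref{thm:sieve}, any given integer is
chosen with probability $O(\ell^{-1}\log Y)$. The products $kD$, with
$k\le Y$ and $D$ a $Y$-rough number, are distinct. So for some choice,
which we now fix,
\[
\sum_{k\le Y}\sum_i\ell\,|(f-g)(kD_i)|^2\ll\|f-g\|^2\log Y
\le\eps N\log Y \,.
\]

For $k\le Y$ put $\Phi_k(x)=f(kD_i)$ when $x\in I_i$, and let
$\psi_t(k)=\cM\Phi_k(t)$. As $Y\ell\le\sqrt H$, we get from
\eqref{eq:lip} that $g(kD_i)=G(kx,kb)+O(H^{-1/2})$ for $x\in I_i$. Both
$g(kD_i)$ and $G(kx,kb)$ vanish when $x>3N/k$, and so does $\Phi_k(x)$.
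Writing
\[
\cE(t)=\sum_{k\le Y}|\psi_t(k)-c_t(kb)k^{-1/2+it}|^2 \,,
\]
we conclude that
\begin{equation}\label{eq:E}
\int_\RR\cE(t)\,dt=\sum_{k\le Y}\int_0^\infty|\Phi_k(x)-G(kx,kb)|^2dx
\ll\eps N\log Y \,.
\end{equation}
On $I_i$ the function $\sum_{j=0}^{J-1}\Phi_{d(n+j)}$ equals
$S_{dD_i}f(n)$, which has norm at most $2$. So for all $d,n,J\ge1$ with
$d(n+J)\le Y$,
\begin{equation}\label{eq:S}
\int_\RR|S_d\psi_t(n)|^2dt\le\frac{12N}{dn} \,.
\end{equation}

\emph{Step 3: One band of frequencies.} Fix an integer
$B\ge8(s_0+1)/\delta$, so that $N^{2/B}\le\sqrt Y$. Suppose that
$\max(Q,Z_0(Q,B))\le Z\le\sqrt Y$, and let
$E=\{t:Z^{B/2}<|t|\le Z^B\}$. For $t\in E$ and each $Z$-rough
$r\le\sqrt Y$, apply Lemma \ref{lem:freq} to
\[
\psi(k)=\psi_t(rk) \,,\qquad c(k)=r^{-1/2+it}c_t(rkb) \,.
\]
As $rb$ is coprime to $Q$, we have $\|c\|_Q^2=\|c_t\|_Q^2/r$. Sum over
$r$ and integrate over $E$. The products $rk$ with $k\le Z$ are distinct
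and at most $Y$, so the terms $E_1$ add up to at most $\cE(t)$. The terms
$E_2$ are bounded by \eqref{eq:S}, with $rd$ in place of $d$. With
$\rho=\sum_r1/r$ we obtain
\[
\rho N\nu(E)\log Z\ll\int_E\cE(t)\,dt+\frac{\rho N\log Z}J \,.
\]
Moreover $\rho\ge\prod_{p\le Z}(1-1/p)\sum_{n\le\sqrt Y}1/n
\gg\log Y/\log Z$. Hence
\begin{equation}\label{eq:oneband}
\nu(E)\ll\frac1{N\log Y}\int_E\cE(t)\,dt+\frac1{(\log\log Z)^2} \,.
\end{equation}

\emph{Step 4: Summation.} Let $Z_*$ be a large constant and put
$K=Z_*^{B/2}$. The bands belonging to $Z=Z_*^{2^i}$, $i\ge0$, partition
$\{|t|>K\}$. Those which meet $[-N,N]$ have $Z\le\sqrt Y$. By
\eqref{eq:E} and \eqref{eq:oneband},
\[
\nu(\{K<|t|\le N\})\ll\eps+\sum_{i\ge0}\frac1{(i+\log\log Z_*)^2} \,.
\]
The series is less than $\eps$ when $Z_*$ is large enough.
\end{proof}

\section{The structure of sequences of bounded discrepancy}
\label{sec:main}
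We now assemble the three steps. They give an approximation by step
functions, which we then rewrite in terms of characters.

\begin{definition}
Let $Q,R,N\in\NN$. The {\bf cells} are the sets
\[
\{m:\ (i-1)N/R<m\le iN/R,\ m\equiv y\ (\mathrm{mod}\ Q)\} \,,
\qquad1\le i\le R,\quad y\in\ZZ/Q\ZZ \,.
\]
We denote by $Pf$ the sequence obtained from $f\in\cD_N$ by averaging
over each cell.
\end{definition}

\begin{proposition}\label{prop:cells}
For every $\eps>0$ there are $Q,R$ such that $\|f-Pf\|^2\le\eps N$ for
all $N$ and all $f\in\cD_N$.
\end{proposition}
\begin{proof}
It suffices to prove the bound $O(\eps N)$ for small $\eps$. We may also
assume $N\ge N_0(\eps)$. Indeed, replacing $R$ by $RN_0$ refines the
partition, and for $N<N_0$ it leaves at most one point in each cell.

Take $Q,\delta,H$ from Theorem \ref{thm:power}, and let $g,G,c_t,K$ be as
in Section \ref{sec:mellin}. Put
\[
G_K(x,y)=(2\pi)^{-1/2}\int_{-K}^Kc_t(y)x^{-1/2+it}dt \,.
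\]
Proposition \ref{prop:mellin} says that
$Q^{-1}\sum_y\int_0^\infty|G-G_K|^2dx\ll\eps N$. Since
$\int|c_t(y)|^2dt\le2N$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:smooth}
|\partial_xG_K(x,y)|\ll_\eps1/N\qquad(x\ge\eps N) \,.
\end{equation}
Recall that $G(x,m)=g(m)$ for $m-Q<x\le m$ and that
$\|f-g\|^2\le\eps N$. For large $N$ it follows that
\[
\sum_{2\eps N\le m\le N}|f(m)-G_K(m,m)|^2\ll\eps N \,.
\]
By \eqref{eq:smooth} we can choose $R\ge1/\eps$, depending only on
$\eps$, so that $G_K(m,m)$ varies by at most $\eps$ on each cell inside
$[2\eps N,N]$. The other cells contain $O(\eps N)$ points. So $f$ is
within squared distance $O(\eps N)$ of a sequence constant on the cells,
and $Pf$ is the closest such sequence.
\end{proof}

Two elementary facts are needed for the translation into characters.

\begin{itemize}
\item[(a)] Let $r$ run through the divisors of $Q$, and $\chi$ through
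all characters modulo $Q/r$. The function $\chi(n/r)$ is supported on
$\{n:(n,Q)=r\}$, and these functions form an orthogonal basis of the
$Q$-periodic functions. A function bounded by $1$ has coefficients
bounded by $1$.
\item[(b)] Let $u$ be bounded and piecewise continuous on $(0,1]$, and
let $\eta>0$. Then there is a finite sum $u_1(x)=\sum_tb_tx^{it}$ with
$\sum_{n\le N}|(u-u_1)(n/N)|^2\le\eta N$ for all large $N$. Indeed, the
functions $x^{it}$ span a dense subspace of $L^2(0,1)$, by uniqueness of
the Fourier transform, and $|u-u_1|^2$ is Riemann integrable.
\end{itemize}

With these in hand we can prove the inverse theorem.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there are a finite set $\cB$ of twisted characters and
a constant $C$ with the following property. Let $N\in\NN$, and let
$f(1),\ldots,f(N)$ be vectors in a complex Hilbert space $\cH$ such that
\[
|f(d)+f(2d)+\cdots+f(nd)|\le1\qquad\mbox{whenever } nd\le N \,.
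\]
Then there are $v_\beta\in\cH$ with $|v_\beta|\le C$ and
\[
\frac1N\sum_{n=1}^N\Big|f(n)-\sum_{\beta\in\cB}\beta(n)v_\beta\Big|^2
\le\eps \,.
\]
\end{theorem}
\begin{proof}
Extend $f$ by zero, so that $f\in\cD_N$. Apply Proposition
\ref{prop:cells} with $\eps/9$, and assume first that $N$ is large. On
the interval $I_i=((i-1)N/R,iN/R]$, the sequence $Pf$ agrees with a
$Q$-periodic function $a_i$ bounded by $1$. Expand $a_i$ as in (a).

The coefficients of the principal characters are negligible. Indeed, the
sum of $f$ over the multiples of any $d$ in $I_i$ has norm at most $2$.
Inclusion and exclusion give, for $r\mid Q$,
\begin{equation}\label{eq:principal}
\sum_{m\in I_i,\ (m,Q)=r}f(m)=O(Q) \,.
\end{equation}
Each cell has $N/(QR)+O(1)$ points. So the mean of $a_i$ over
$\{y:(y,Q)=r\}$ is $O(Q^2R/N)$.

Discard these coefficients, and replace each $1_{I_i}(n)$ by a finite sum
$\sum_tb_t(n/N)^{it}$ according to (b), with $\eta$ small in terms of
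$\eps,Q,R$. For $N\ge N_0(\eps)$, each of the two operations changes the
sequence by at most $\sqrt{\eps N}/3$ in $\ell^2([1,N])$. The result is a
combination of twisted characters from a fixed finite set, with bounded
coefficients.

For $N<N_0$, add to $\cB$ the functions $\chi_3(n/r)$ with $r\le N_0$,
where $\chi_3$ is the non-principal character modulo $3$. Those with
$r\le N$ form a triangular basis of $\CC^N$, so they represent $f$
exactly, with coefficients bounded in terms of $N_0$.
\end{proof}

\begin{remark}
(a) By Lemma \ref{lem:examples}, the approximating sums have discrepancy
$O_\eps(1)$. So the theorem is a characterisation. A family of sequences
can be approximated in mean square, to each accuracy, by sequences of
uniformly bounded discrepancy if and only if it can be so approximated by
bounded combinations of finitely many twisted characters.

(b) An exceptional set has to be allowed. Assign opposite signs, in
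either order, to the $(2i-1)$-th and the $2i$-th prime for each $i$, and
put $f=0$ elsewhere. All these sequences have discrepancy one, and no
finite dimensional space approximates them all uniformly.

(c) We have not tried to obtain explicit bounds for $|\cB|$ or for the
twists $t$.
\end{remark}

\section{Application to correlations and partial colourings}
\label{sec:appl}
In this last section we combine the structure theory with the inequality
of Proposition \ref{prop:local}. This gives bounds of the optimal order
for the moduli involved.

\subsection{Major arcs and a single character}
Tao \cite[Remark 1.15]{Tao1} notes a resemblance between his argument and
the circle method. For sequences of bounded discrepancy the major arcs
appear literally.

\begin{theorem}\label{thm:arcs}
For all $q_0\in\NN$ and $\eps>0$ there is $K$ with the following
property. Let $\mathfrak m$ be the set of $\alpha\in\TT$ at distance more
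than $K/N$ from every fraction with denominator at most $q_0$. Then, for
all large $N$ and all $f\in\cD_N$,
\[
\int_{\mathfrak m}|\widehat f(\alpha)|^2d\alpha
\le\Big(\frac{160}{q_0}+\eps\Big)N \,.
\]
\end{theorem}
\begin{proof}
Apply Proposition \ref{prop:cells} with $\eps/8$. Summing a geometric
series over each cell gives $|\widehat{Pf}(\alpha)|\le QR/|Q\alpha|_\TT$.
So, for large $K$,
\[
\sigma_f(\{|Q\alpha|_\TT>K/N\})\le\eps/4+4Q^2R^2/K\le\eps/2 \,.
\]
The rest of $\mathfrak m$ lies within $K/N$ of the finite set of
fractions $a/Q$ whose reduced denominator exceeds $q_0$. By Proposition
\ref{prop:local}, every weak limit of the $\sigma_f$ gives that finite
set mass at most $160/q_0$. Weak compactness completes the argument.
\end{proof}

\begin{corollary}\label{cor:corr}
For every $\delta\in(0,1]$ there are $c,K'>0$ with the following
property. Let $N$ be large, and let $f\in\cD_N$ satisfy
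$\|f\|^2\ge\delta N$. Then there is a twisted character
$\beta(n)=\chi(n/r)n^{it}$ of level at most $321/\delta$, with
$|t|\le K'$, such that
\[
\Big|\sum_{n\le N}\overline{\beta(n)}f(n)\Big|\ge cN \,.
\]
\end{corollary}
\begin{proof}
Use Theorem \ref{thm:arcs} with $q_0=\lceil320/\delta\rceil$ and
$\eps=\delta/4$. The complement of $\mathfrak m$ has length
$O_\delta(1/N)$ and $\sigma_f$-mass at least $\delta/4$. Hence
$|\widehat f(a/q+\theta/N)|\gg_\delta N$ for some $q\le q_0$ and
$|\theta|\le K$. Since $|\widehat f\,'|\le2\pi N^2$, we may take $\theta$
from a finite set depending only on $\delta$.

Expand $e(an/q)$ by fact (a), with $q$ in place of $Q$, and approximate
$e(\theta x)$ by fact (b). One of the resulting $O_\delta(1)$ functions
$\chi(n/r)n^{it}$ has correlation $\gg_\delta N$ with $f$. If $\chi$ were
principal, the argument for \eqref{eq:principal} and partial summation
would make this correlation $O_\delta(\log N)$. So $\chi$ is
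non-principal.
\end{proof}

\begin{remark}
The orders $1/q_0$ and $1/\delta$ cannot be improved. For an odd prime
$q$, let $f(n)=\pm1$ when $n\equiv\pm1\pmod q$, and $f(n)=0$ otherwise.
Its non-zero values alternate along every homogeneous progression, so
$\disc(f)=1$. Its mean square is $2/q$, and all its frequencies have
denominator $q$.

The dilation by $r$ is also needed. The sequence $\chi_3(n/3)$ has
discrepancy one and mean square $2/9$, but its correlation with any fixed
$\chi(n)n^{it}$ is bounded.
\end{remark}

\subsection{Partial colourings}
Rounding $Pf$ to the nearest integer in Proposition \ref{prop:cells}
gives the following.

\begin{corollary}
For all $C,\eps>0$ there are $Q,R$ such that every integer valued
sequence on $[1,N]$ of discrepancy at most $C$ agrees, outside at most
$\eps N$ points, with a sequence which is constant on each of the $QR$
cells.
\end{corollary}

In particular, suppose that $A\subset\NN$ can be coloured with signs so
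that the discrepancy is finite. Then, for every $N$, the set $A\cap[1,N]$
differs from a union of cells in at most $\eps N$ points. The integers
prime to $3$ can be so coloured. The set
\[
\{n:\ 3\nmid n,\ \lfloor(\log n)^2\rfloor\mbox{ is even}\}
\]
cannot, as its relative density in each cell tends to a limit which is at
most $1/2$, while its density is $1/3$. Yet near $N$ this set is periodic
on stretches of length comparable to $N/\log N$.

\end{document}
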